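\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\A{\mathcal{A}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Finite Time Blow-up of All Supercritical Mass Solutions for the Fully Parabolic Critical Patlak-Keller-Segel Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fully parabolic Patlak-Keller-Segel system in $\R^d$, $d\geq 3$, with the critical diffusion power $m=2-2/d$. We prove that every solution with supercritical mass blows up in finite time. No symmetry or energy condition is imposed, and the relaxation time of the chemical is arbitrary. For any mass, we also prove that global solutions are bounded, and that blow-up occurs at the rate $(T-t)^{-d/2}$, up to an arbitrarily small loss in the exponent. The main tools are a monotonicity formula based on Steiner symmetrization, and a barrier argument showing that a concentrated aggregate cannot lose mass.
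\end{abstract}

\section{Introduction}
The Patlak-Keller-Segel (PKS) models describe diffusing cells that are attracted by a chemical of their own making \cite{ks}. A basic question is whether the total mass decides between spreading and collapse. In this paper we consider the fully parabolic model with degenerate diffusion in dimension $d\geq3$,
\begin{equation}\left\{
\begin{aligned}
u_t&=\Delta u^m-\nabla\cdot(u\nabla v), &&u_0\in L^1_+(\R^d;(1+|x|^2)dx)\cap L^\infty(\R^d),\\
\tau v_t&=\Delta v+u, &&v_0\in H^1(\R^d)\cap W^{1,\infty}(\R^d),
\end{aligned}\right.\label{pks}
\end{equation}
where $\tau>0$ is the relaxation time of the chemical. We always take the critical power $m=2-2/d$, and we write $M=\int u_0$.

Let $\Gamma(x)=|x|^{2-d}/((d-2)\sigma_d)$, where $\sigma_d=|\mathbb S^{d-1}|$. Put $c=\Gamma*u$ and $w=v-c$. The system dissipates the \emph{free energy}
\begin{equation}
F=\int\Big(\frac{u^m}{m-1}-uv+\frac{|\nabla v|^2}{2}\Big)=\F(u)+\frac12\|\nabla w\|_2^2,\qquad
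\F(u):=\int\Big(\frac{u^m}{m-1}-\frac{uc}2\Big).\label{energy}
\end{equation}
By \cite{bcl}, there is a critical mass $M_c$ such that $\F\geq0$ on densities of mass at most $M_c$, while $\F$ is unbounded below at any larger mass. The minimizers of mass $M_c$ have zero energy and form the family
$$U_{\lambda,a}(x)=\lambda^{-d}U\big((x-a)/\lambda\big),\qquad \lambda>0,\ a\in\R^d.$$
Here $U$ is the positive radial solution of $\frac m{m-1}\Delta U^{m-1}+U=0$ in $B(0,1)$ with zero boundary values, extended by zero.

$\circ$~\textit{Parabolic-elliptic case:}

When $\tau=0$, solutions with $M\leq M_c$ are global, and solutions with negative energy blow up \cite{bcl}. Yao \cite{y} determined the asymptotic behavior of compactly supported radial solutions with $M\leq M_c$, and Bedrossian and Kim \cite{bk} proved blow-up of radial solutions with $M>M_c$. Both papers use the mass comparison principle of \cite{ky}, which needs radial symmetry; see also the survey \cite{ccy}.

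$\circ$~\textit{Fully parabolic case:}

When $\tau>0$, neither mass comparison nor a closed Virial identity is available. Blanchet and Lauren\c cot \cite{bl} constructed global solutions for $M<M_c$. They left larger masses open, and pointed out that global solutions with $M>M_c$ might exist. This does happen for the classical model in the plane: for large $\tau$ there are global solutions of mass above $8\pi$ \cite{bcd,bgk}. The closest blow-up result is due to Lauren\c cot and Mizoguchi \cite{lm}. It concerns radial solutions with negative energy in dimensions $3$ and $4$, with a degradation term added to the second equation. For radial blow-up with weaker diffusion we refer to \cite{win,cf}.

We prove that \eqref{pks} has no global solution with $M>M_c$. The difficulty is that the two equations scale differently. At length $\ell$ the cells evolve on the time scale $\ell^d$, and the chemical on the time scale $\tau\ell^2$. A small aggregate therefore has to drag its chemical along, and it hardly moves. Several tiny aggregates of mass $M_c$ can then have negative total energy and almost no dissipation. So the usual route to blow-up, a superlinear lower bound for the dissipation in terms of $-F$, is not available.

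In Section 3.2 we show that a bounded global solution has $M\leq M_c$. We prove that the rescaled energy of \cite{bcl} is almost monotone in spite of the drag. For this we dilate each chord of each level set of $u$ about its own midpoint, and not about the origin. The sign needed comes from continuous Steiner symmetrization \cite{br}. This tool was applied to stationary solutions in \cite{chvy}, and to lower bounds for the dissipation in \cite{shu}.

In Section 3.3 we show that an unbounded solution blows up in finite time. If the smallest length scale of the solution decreases with little loss of energy, then the solution is locally close to some $U_{\lambda,a}$. We show that $\lambda^2$ then decreases at a rate proportional to the mass excess of this aggregate, and that the excess cannot decrease. Hence shrinking, once started, does not slow down. The first step is a modulated Virial argument in the spirit of \cite{mr}. The second is a smooth version of $L^1$ comparison with a barrier, as in \cite{bh}.

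\emph{Outline of the Paper.} Section 2 contains estimates for densities with small dissipation, in which time plays no role. Section 3 applies them to \eqref{pks}.

\subsection{Summary of Results}
Solutions are locally bounded weak solutions on a maximal time interval $[0,T)$, as defined in Section 3.1. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose $d\geq3$, $m=2-2/d$ and $\tau>0$. Then every solution to \eqref{pks} with mass $M>M_c$ blows up in finite time: $T<\infty$ and $\limsup_{t\to T}\|u(\cdot,t)\|_\infty=\infty$.
\end{theorem}

By \cite{bl}, the threshold $M_c$ cannot be lowered. Theorem \ref{thm:main} is contained in the next result, which holds for every mass.

\begin{theorem}\label{thm:alt}
Suppose $d\geq3$, $m=2-2/d$ and $\tau>0$. Let $(u,v)$ be a solution to \eqref{pks}, and let $N(t)=\sup_{s\leq t}\|u(\cdot,s)\|_\infty$.
\begin{itemize}
\item If $N$ is bounded, then $T=\infty$ and $M\leq M_c$. (Theorem \ref{thm:bounded})
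\item If $N$ is unbounded, then $T<\infty$, and for every $\eta>0$ there is $C$ such that
$$C^{-1}(T-t)^{-d/2}\leq N(t)\leq C(T-t)^{-d/2-\eta}\quad\text{for $t$ near $T$.}$$
In particular there is no blow-up in infinite time. (Theorem \ref{thm:unbounded})
\end{itemize}
\end{theorem}

\section{Densities with Small Dissipation}
Fix $M>0$. Constants may depend on $d$ and $M$. We write $B_r=B(0,r)$, $u(E)=\int_Eu$ and $M_2(u)=\int|x|^2u$. We also set
$$p=\frac m{m-1}u^{m-1},\qquad q=\frac d{d-2},\qquad f(\sigma)=\Big(\frac{m-1}m\sigma_+\Big)^q,\qquad \Pi=f^m .$$
Thus $u=f(p)$, $f\in C^1(\R)$ and $\Pi'=f$. On $\{u>0\}$ let $\beta=\nabla c-\nabla p$, and define the \emph{dissipation}
$$\D(u)=\int u|\beta|^2 .$$
Let $\A$ be the set of bounded continuous $u\geq0$ with $\int u\leq M$, $M_2(u)<\infty$, $u^m\in H^1$ and $\D(u)<\infty$. Since $\nabla u^m=u\nabla c-u\beta$, for Lipschitz vector fields $Y$ we have
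\begin{equation}
\int u\,Y\cdot\beta=\int u^m\,\nabla\cdot Y+\int u\,Y\cdot\nabla c,\qquad\text{in particular}\quad\int u\,x\cdot\beta=(d-2)\F(u).\label{virial}
\end{equation}
The rescaling $u\mapsto r^du(x_0+r\,\cdot)$ preserves $\A$. It multiplies $\F$, $\beta$ and $\D$ by $r^{d-2}$, $r^{d-1}$ and $r^{2d-2}$ respectively.

\subsection{Steiner symmetrization and limits of nearly stationary densities}
Let $u\in\A$ and let $e$ be a unit vector. For $0<h<u(x)$, let $S$ be the maximal segment through $x$, parallel to $e$, on which $u>h$. It is bounded for almost every line. Let $z=z_S$ be the $e$-component of its midpoint. We write
$$[\Theta]_e=\int_{\R^d}\int_0^{u(x)}\Theta\,dh\,dx=\int\Big(\int_S\Theta\Big)d\pi(S),$$
where $\pi$ integrates over lines and heights, and counts the segments on each line.

\begin{lemma}[\textbf{Steiner inequality}]\label{lem:steiner}
Let $g(z)=z$ or $g(z)=\tanh z$. Then $[g(z)(x\cdot e-z)]_e=0$, and
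\begin{equation}
-[g(z)\,\beta\cdot e]_e=\frac12\iint\big(g(z_S)-g(z_{S'})\big)\,\Xi(S,S')\,d\pi\,d\pi\geq0,\label{steiner}
\end{equation}
where $\Xi(S,S')=-\int_S\int_{S'}\partial_e\Gamma(x-x')$ has the sign of $z_S-z_{S'}$. If $S,S'\subset B_R$, then $|\Xi|\geq C_R^{-1}|S||S'||z_S-z_{S'}|$. Moreover, for every $x$,
\begin{equation}
\int_{\mathbb S^{d-1}}\int_0^{u(x)}|x\cdot e-z|\,dh\,de\leq Cu(x)^{1-1/d}.\label{chord}
\end{equation}
\end{lemma}

\begin{proof}
On each segment $z$ is the mean of $x\cdot e$. This gives the first identity, and also $[z^2]_e\leq M_2(u)$. As $|\nabla\Gamma|*u$ is bounded, all integrals below converge absolutely. Since $u=h$ at both ends of $S$, we have $\int_S\partial_ep=0$ for $\pi$-a.e.\ $S$. So we may replace $\beta$ by $\nabla c$, and symmetrizing gives the identity in \eqref{steiner}.

A convolution of even nonincreasing functions on the line is even and nonincreasing. Hence, for any radially decreasing kernel $\Gamma_1$, the integral $\int_S\int_{S'}\Gamma_1(x-x')$ is an even nonincreasing function of the offset $z_S-z_{S'}$. This gives the sign of $\Xi$. For the lower bound write $\Gamma=\Gamma_1+\eps(4R^2-|x|^2)_+$, with $\eps$ so small that $\Gamma_1$ is radially decreasing. The second term contributes exactly $2\eps|S||S'|(z_S-z_{S'})$.

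Finally, let $\varrho(e)$ be the distance from $x$ to $\{u\leq h\}$ in the direction $e$. Then $2|x\cdot e-z|\leq\varrho(e)+\varrho(-e)$, and $\int\varrho^d\,de\leq d\,|\{u>h\}|\leq dM/h$. Integrating $h^{-1/d}$ gives \eqref{chord}.
\end{proof}

\begin{lemma}[\textbf{regularity for small mass}]\label{lem:reg}
There is $\eps_0>0$ with the following property. Let $u\in\A$, let $E\subset\R^d$ be a Borel set, and let $E'$ be its neighborhood of width $\rho$. If $u(E')\leq\eps_0$, then
$$\|u\|_{L^2(E)}^m+\int_E|\nabla u^m|\leq C_\rho\Big(u(E')+\int_{E'}u|\beta|\Big).$$
\end{lemma}

\begin{proof}
By scaling take $\rho=1$. Let $\chi=(1-\operatorname{dist}(\cdot,E))_+$, $g=\chi^du$ and $\eps=u(E')$. Since $md/(d-1)=2$, the Sobolev inequality gives
$$C^{-1}\|g\|_2^m\leq\int|\nabla g^m|\leq\int_{E'}u|\beta|+\int\chi^{2d-2}u|\nabla c|+C\int\chi^{2d-3}u^m.$$
From $\chi(x)^{d-1}\leq C\chi(y)^{d-1}+C|x-y|^{d-1}$ we get $\chi^{d-1}|\nabla c|\leq C|\nabla\Gamma|*(\chi^{d-1}u)+C$. By the Hardy-Littlewood-Sobolev and H\"older inequalities, the second integral is then at most
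$$C\|\chi^{d-1}u\|_{2d/(d+1)}^2+C\eps\leq C\eps^{2/d}\|g\|_2^m+C\eps.$$
The third integral is at most $\eps^{2-m}\|g\|_2^{2m-2}\leq\delta\|g\|_2^m+C_\delta\eps^m$. For small $\delta$ and $\eps_0$ the terms containing $\|g\|_2^m$ can be absorbed.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\Lambda\geq0$. Suppose that $u_n\in\A$ converges vaguely to a measure $\nu$, and that $\int u_n|\beta_n-\Lambda x|^2\to0$. Then either $\nu$ is a multiple of a Dirac mass (possibly zero), or $\nu$ is a bounded function of mass at most $M_c$. In the second case, if $\Lambda=0$, then $\nu=U_{\lambda,a}$ for some $\lambda$ and $a$.
\end{proposition}

\begin{proof}
Assume $\nu\neq0$.

\emph{Step 1: symmetry.} Fix $e$. Since $[\tanh z\;x\cdot e]_e=[z\tanh z]_e\geq0$, we have
$$0\leq-[\tanh z\;\beta_n\cdot e]_e\leq-[\tanh z\;(\beta_n-\Lambda x)\cdot e]_e\to0.$$
By Lemma \ref{lem:steiner},
$$\iint_{S,S'\subset B_R}|S||S'|(z_S-z_{S'})^2\,d\pi_n\,d\pi_n\to0$$
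for each $R$, and hence also for some $R=R_n\to\infty$. The segments not contained in $B_{R_n}$ put mass at most $2rM/(R_n-r)$ in a fixed ball $B_r$, so we may discard them. The remaining segments have total mass bounded below. Slide each of them along $e$ until its midpoint lies on $\{x\cdot e=\bar z_n\}$, where $\bar z_n$ is the mean of $z_S$. The mean square displacement tends to zero, so the vague limit is still $\nu$. The new densities are symmetric decreasing in the direction $e$ about these hyperplanes. As $\nu$ is finite and nonzero, $\bar z_n$ is bounded.

Thus for every $e$, the measure $\nu$ is symmetric decreasing about a hyperplane normal to $e$. Each such hyperplane contains the unique minimum point $a$ of the strictly convex function
$$y\mapsto\int\big(\sqrt{1+|x-y|^2}-\sqrt{1+|x|^2}\big)\,d\nu(x).$$
Hence $\nu=\nu_0\delta_a+\rho$, where $\rho$ is a nonincreasing function of $r=|x-a|$.

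\emph{Step 2: the limit equation.} Suppose $\rho\neq0$. Near any point that is not an atom of $\nu$, Lemma \ref{lem:reg} bounds $u_n$ in $L^2$ and $u_n^m$ in $W^{1,1}$. So locally $u_n^m\to\rho^m$ in $L^1$, $u_n\rightharpoonup\rho$ in $L^2$, and $\nabla c_n\to\nabla\Gamma*\nu$ in $L^2$. Therefore $\nabla\rho^m=\rho(\nabla\Gamma*\nu-\Lambda x)$ away from $a$. Symmetry forces $\Lambda a=0$, and the pressure of $\rho$ satisfies
\begin{equation}
p'(r)=-\frac{\nu(B(a,r))}{\sigma_dr^{d-1}}-\Lambda r\qquad\text{where }\rho>0.\label{ode}
\end{equation}
If $\nu_0>0$, then $\rho\geq C^{-1}r^{-d}$ near $a$, which is not integrable. So $\nu_0=0$. Then $\rho\in L^2_{loc}$, and $\rho\leq Cr^{-d/2}$ near $a$. By \eqref{ode}, a bound $\rho\leq Cr^{-k}$ with $2<k<d$ improves to $\rho\leq Cr^{-q(k-2)}$, and $d-q(k-2)=q(d-k)$. After finitely many steps we find that $\rho$ is bounded. If $\Lambda=0$, uniqueness for \eqref{ode} with given $p(0)$ shows that $\rho=U_{\lambda,a}$.

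\emph{Step 3: the mass when $\Lambda>0$.} We use a stationary form of mass comparison \cite{ky}. Suppose $\int\rho>M_c$. The inequality $U_{\lambda,0}(B_r)\leq\rho(B_r)$ holds for all $r$ when $\lambda$ is large, and fails for some $r$ when $\lambda$ is small. For the least admissible $\lambda$ there is a contact radius $r_0\geq0$, at which the masses and the densities agree. The common density is positive, because $\rho(B_{r_0})\leq M_c<\int\rho$. By \eqref{ode}, the pressure of $\rho$ minus that of $U_{\lambda,0}$ has derivative at most $-\Lambda r$ just to the right of $r_0$. There $\rho<U_{\lambda,0}$, and so $\rho(B_r)<U_{\lambda,0}(B_r)$. This is a contradiction.
\end{proof}

We write $V=\Gamma*U$ and $V_{\lambda,a}=\Gamma*U_{\lambda,a}$.

\begin{corollary}\label{cor:dec}
Suppose that $u_n\in\A$ is bounded in $C^\alpha(\R^d)$ for some $\alpha>0$, and that $\D(u_n)\to0$. Then $\F(u_n)\to0$. Along a subsequence, there are finitely many scales $\lambda_i$ (possibly none) and mutually diverging points $a_{i,n}$ such that
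$$u_n-\sum_iU_{\lambda_i,a_{i,n}}\to0\ \text{ uniformly},\qquad c_n-\sum_iV_{\lambda_i,a_{i,n}}\to0\ \text{ in }C^1(\R^d).$$
\end{corollary}

\begin{proof}
By Proposition \ref{prop:rigid}, every nonzero locally uniform limit of translates of $u_n$ is some $U_{\lambda,a}$. Extract such limits until the remainder tends to zero uniformly. This takes at most $M/M_c$ steps. The remainder is bounded in $L^1$, so it tends to zero in $L^r$ for all $r>1$. The convergence of $c_n$ follows, and so does $\F(u_n)\to\sum_i\F(U_{\lambda_i,0})=0$.
\end{proof}

\subsection{Estimates near a stationary solution}
Matter near an aggregate falls into it, and so it is detected by the dissipation. The next lemma makes this quantitative. Let $A_r=B_{2r}\setminus B_r$ and $A'_r=B_{16r}\setminus B_{r/8}$. Note that $A'_r$ is a union of seven dyadic annuli.

\begin{lemma}\label{lem:annuli}
For every $\vartheta>0$ there is $\eta>0$ such that, if $u\in\A$, $u(B_{r/16})\geq M_c-\eta$ and $r^{2d-2}\D(u)\leq\eta$, then
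$$u(A_r)\leq\vartheta\,u(A_r')+Cr^{d-1}\int_{A_r'}u|\beta|.$$
\end{lemma}

\begin{proof}
Take $r=1$. By Proposition \ref{prop:rigid}, as $\eta\to0$ every vague limit of such densities is supported in $\overline{B}_{1/16}$. Hence $\omega:=\int_{|x|\geq1/8}|x|^{1-d}u$ is as small as we wish, and so is $\eps:=u(A_1')$.

Apply \eqref{virial} with $Y=\zeta(|x|)x/|x|$, where $0\leq\zeta\leq1$, $\zeta=1$ on $[1,2]$, and $\zeta$ is supported in $(\frac12,4)$. Let $E=B_8\setminus B_{1/4}$. The mass in $B_{1/4}$ contributes at least $\zeta/C$ to $-Y\cdot\nabla c$. The mass outside $B_8$ contributes at most $C\omega\zeta$ in absolute value. Therefore
$$C^{-1}u(A_1)\leq\int_Eu|\beta|+C\int_Eu^m+C\|u\|^2_{L^{2d/(d+1)}(E)}+C\omega\eps.$$
Let $X=\eps+\int_{A_1'}u|\beta|$. Lemma \ref{lem:reg} and H\"older's inequality give
$$\|u\|^2_{L^{2d/(d+1)}(E)}\leq C\eps^{\frac2d}X,\qquad\int_Eu^m\leq C\eps^{\frac2d}X^{\frac{d-2}{d-1}}\leq C\eps^{\frac2d-\frac1{d-1}}X.$$
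Since $\frac2d>\frac1{d-1}$, the lemma follows.
\end{proof}

Let $\mu>0$ be the value of $V$ on $\partial B_1$, and let $P=V-\mu$, so that $U=f(P)$. The function $\psi=x\cdot\nabla V+(d-2)V$ vanishes outside $B_1$ and satisfies $-\Delta\psi=\nabla\cdot(xU)$. Hence
\begin{equation}
\int U\,x\cdot\nabla\varphi=\int\psi\,\Delta\varphi\qquad\text{for }\varphi\in H^2_{loc}.\label{psi}
\end{equation}
Define $\Omega(\varphi)=\big(\int U\nabla\varphi,\int Ux\cdot\nabla\varphi\big)\in\R^{d+1}$. Then
\begin{equation}
\Omega(\partial_iV)=\big(-\tfrac1d\|U\|_2^2\,e_i,\,0\big),\qquad\Omega(\psi)=\big(0,\,-\|\nabla\psi\|_2^2\big),\label{basis}
\end{equation}
and these vectors form a basis. Fix $\phi\in C_c^\infty(B_3)$ with $\phi=|x|^2/2$ on $B_2$, and let $\gamma=(d-2)\mu$.

\begin{proposition}\label{prop:error}
Given $K$ and $\alpha>0$, there are $\eta,C>0$ with the following property. Suppose $u\in\A$, $\|u\|_{C^\alpha}\leq K$, $\D(u)\leq\eta$, and $|\nabla c-\nabla V|\leq\eta$ on $B_1$. Let $E=\D(u)+|\Omega(c-V)|^2$. Then
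\begin{gather}
\|u-U\|_{L^2(B_4)}^2+\|\nabla(c-V)\|_{L^2(B_2)}^2+u(B_4\setminus B_2)\leq CE,\label{dist}\\
\Big|\int u\,\beta\cdot\nabla\phi+\gamma\big(u(B_2)-M_c\big)\Big|\leq CE.\label{excess}
\end{gather}
\end{proposition}

\begin{proof}
It suffices to prove the estimates along a subsequence of an arbitrary sequence with $\eta\to0$. We omit the index and write $\D=\D(u)$. By Corollary \ref{cor:dec}, $u\to U$ locally uniformly and $c\to V$ in $C^1_{loc}$.

\emph{Step 1: $u$ is nearly a function of $c$.} Let $\varphi=c-\mu'$, where the constant $\mu'$ is chosen so that $\xi=p-\varphi$ has mean zero on $B_{1/2}$. Then $\mu'\to\mu$. As $u$ is bounded below on $B_{1/2}$, the Poincar\'e inequality gives $\int_{B_{1/2}}\xi^2\leq C\D$. Define the nonnegative functions
$$\Psi=\int_\varphi^p(\sigma-\varphi)f(\sigma)\,d\sigma,\qquad H=\int_\varphi^p(\sigma-\varphi)f'(\sigma)\,d\sigma=\frac{u^m}{m-1}-\varphi u+\Pi(\varphi).$$
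Since $p$ and $\varphi$ are bounded, we have $\Psi+H\leq C\xi^2$ and
\begin{equation}
u\xi^2+|u-f(\varphi)|^2+u\varphi_-\leq CH.\label{H}
\end{equation}
Indeed, if $\varphi\leq0$ then $H=u(p/m+\varphi_-)$. If $\varphi>0$, use $H\geq C^{-1}f'(p)\xi^2$ and the uniform convexity of $u^m$ on bounded intervals.

Now $\Psi$ is a $C^1$ function of $(u^m,\varphi)$, and the chain rule gives
$$\nabla\Psi=-u\xi\beta+H\nabla\varphi.$$
Test this with $Y=\zeta(|x|)x/|x|^d$, where $\zeta$ increases from $0$ to $1$ on $[\frac14,\frac12]$, equals $1$ on $[\frac12,16]$, and decreases to $0$ on $[16,17]$. We have $\nabla\cdot Y\leq0$ outside $B_{1/2}$, and $-Y\cdot\nabla\varphi\geq\zeta/C$. Hence
$$\int\zeta H\leq C\int_{B_{1/2}}\Psi+C\int\zeta u|\xi||\beta|\leq C\D+C\Big(\D\int\zeta H\Big)^{1/2}.$$
So $\int_{B_{16}}H\leq C\D$. By \eqref{H},
\begin{equation}
\|u-f(\varphi)\|_{L^2(B_{16})}^2+u(B_{16}\setminus B_2)\leq C\D.\label{slave}
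\end{equation}

\emph{Step 2: the exterior field.} Use Lemma \ref{lem:annuli} with $7\cdot8^{d-1}\vartheta=\frac12$, for the dyadic radii $r\geq16$ at which it applies. For the remaining dyadic $r\geq 16$ we have $r^{1-d}\leq C\sqrt\D$. Multiply by $r^{1-d}$, sum, and use \eqref{slave} for the innermost annuli. This gives
$$\int_{|x|>2}|x|^{1-d}u\leq C\sqrt\D.$$
Thus $c_{out}=\Gamma*(u1_{|x|>4})$ satisfies $|\nabla c_{out}|\leq C\sqrt\D$ on $B_3$.

\emph{Step 3: linearization.} Let $g=u1_{B_4}-U$. On $B_3$ we have $\varphi-P=\Gamma*g+k+O(\sqrt\D)$ with a constant $k$, and $\varphi-P\to0$ uniformly. Both $f(\varphi)$ and $f(P)$ vanish on $B_4\setminus B_2$. So by \eqref{slave},
$$g=f'(P)(\Gamma*g+k)+o\big(\|g\|_2+|k|\big)+O(\sqrt\D)\qquad\text{in }L^2(B_4).$$
Suppose that $(\|g\|_2+|k|)/\sqrt E$ is unbounded. Divide by $\|g\|_2+|k|$, and use the compactness of $g\mapsto\Gamma*g$ on $L^2(B_4)$. In the limit we obtain a nonzero bounded solution of
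$$-\Delta\chi=f'(P)\chi\ \text{ in }\R^d,\qquad\Omega(\chi)=0.$$

The bounded solutions of this equation are known (compare \cite{clls}); we recall the argument. In each spherical harmonic sector the radial equation has a one-dimensional space of regular solutions. In degree $0$ it is spanned by $x\cdot\nabla P+(d-2)P=\psi-\gamma$, and in degree $1$ by $P'(r)$. Since $P'<0$ for $r>0$, Sturm comparison with $P'$ excludes bounded solutions in higher degrees. By \eqref{basis}, $\chi=0$, which is a contradiction. Hence $\|g\|_2+|k|\leq C\sqrt E$, and \eqref{dist} follows.

\emph{Step 4: the Virial.} By \eqref{virial} and \eqref{slave},
$$\int u\,\beta\cdot\nabla\phi=(d-2)\F(U+g)+\int u\,\nabla\phi\cdot\nabla c_{out}+O(\D).$$
The function $x\cdot\nabla c_{out}$ is harmonic in $B_3$ and vanishes at $0$, so its integral against $U$ is zero. The middle term is therefore $O(E)$. Since $\F(U)=0$,
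$$\F(U+g)=-\mu\int g+\int_{B_4}\Big(\frac{u^m}{m-1}-Pu+\Pi(P)\Big)-\frac12\int g\,\Gamma*g.$$
By convexity of $\Pi$, the middle integrand lies between $0$ and $H+(\varphi-P)g$. Its integral is $O(E)$ by the previous steps, and so is the last term. Finally $\int g=u(B_2)-M_c+O(\D)$, which proves \eqref{excess}.
\end{proof}

\section{Application to the Fully Parabolic Model}

\subsection{Weak solutions and scaling}
It is convenient to write \eqref{pks} as
\begin{equation}
\kappa u_t=-\nabla\cdot(ub),\qquad v_t=\Delta w,\qquad\text{where }b=\nabla v-\nabla p=\beta+\nabla w.\label{kappa}
\end{equation}
After a change of time, \eqref{pks} has this form with $\kappa=1/\tau$. The rescaling
\begin{equation}
u\mapsto\ell^du(\ell x,\ell^2t),\qquad v\mapsto\ell^{d-2}v(\ell x,\ell^2t)\label{scaling}
\end{equation}
preserves the mass, and multiplies both $\kappa$ and $F$ by $\ell^{d-2}$. We therefore assume $\kappa=1$ for the given solution.

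By a \emph{solution} on $[0,T)$ we mean a pair with the following properties. The density $u\geq0$ belongs to $C([0,T);L^1)$. On $\R^d\times(0,T')$, for each $T'<T$, it is bounded and $\nabla u^m$ is square integrable. The first equation holds in distributions, and $v$ is given by Duhamel's formula. We use three standard facts about the porous medium equation with a bounded drift.

\begin{itemize}
\item[\textbf{(S1)}] If $|\nabla v|\leq L$ up to time $t$, then $N(t)\leq C\max\{\|u_0\|_\infty,L^{d/(d-1)}\}$, with $C=C(d,M)$. When $L,\|u_0\|_\infty\leq1$ this is Moser's iteration \cite{al,kz}, and the general case follows from \eqref{scaling}.
\item[\textbf{(S2)}] If $u,|\nabla v|\leq K$, then there are $\alpha\in(0,1)$ and $C$, depending only on $d$ and $K$, such that for $t,t'\geq\kappa$
$$|u(x,t)-u(x',t')|\leq C\big(|x-x'|+|(t-t')/\kappa|^{1/2}\big)^\alpha.$$
See \cite{dib,kz,hz}.
\item[\textbf{(S3)}] The function $u|\nabla p|^2$ is integrable on $\R^d\times(0,T')$, and the chain rule holds for $\int u^m$. It also holds for $\int G(x,t,u)\,dx$ when $G$ is compactly supported in $x$ and $\partial_uG$ is a Lipschitz function of $(x,t,p)$. This follows from the chain rule of \cite{alt}, by using $\max(p,\eps)$ in place of $p$ and letting $\eps\to0$.
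\end{itemize}

Duhamel's formula gives
\begin{equation}
\|\nabla v(t)\|_\infty\leq\|\nabla v_0\|_\infty+C\min\{t^{1/2}N(t),\,N(t)^{1-1/d}\}.\label{gradv}
\end{equation}
Together with (S1), (S2) and Schauder's fixed point theorem, this yields a solution for a time depending only on $M$, $\|u_0\|_\infty$ and $\|\nabla v_0\|_\infty$. So every solution extends to a maximal one, and $T=\infty$ if $N$ is bounded. We do not use uniqueness.

Mass is conserved, $u(t)\in\A$ for a.e.\ $t$, and
\begin{equation}
\frac{dF}{dt}=-D,\qquad D:=\frac1\kappa\int u|b|^2+\|\Delta w\|_2^2,\qquad\frac{dM_2}{dt}=\frac2\kappa\int u\,x\cdot b.\label{diss}
\end{equation}
If $u\leq K$ and $\kappa\leq1$, the Sobolev inequality $\|\nabla w\|_{2d/(d-2)}\leq C\|\Delta w\|_2$ gives
\begin{equation}
\int u|\nabla w|^2\leq C_K\|\Delta w\|_2^2,\qquad\D(u)\leq C_KD.\label{compare}
\end{equation}

\subsection{Bounded solutions have at most critical mass}
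\begin{theorem}\label{thm:bounded}
If $N$ is bounded, then $M\leq M_c$.
\end{theorem}

\begin{proof}
Here $T=\infty$, and constants may depend on the solution.

\emph{Step 1: $F\geq0$.} Since $u$ is bounded, $F$ is bounded below. So $\int_0^\infty D<\infty$, and $M_2\leq C(1+t)$ by \eqref{diss}. If $F(t_0)<0$, then for a.e.\ $t>t_0$, \eqref{virial} and \eqref{compare} give
$$(d-2)^2F(t_0)^2\leq(d-2)^2\F(u)^2\leq M_2\,\D(u)\leq C(1+t)D.$$
This contradicts the integrability of $D$.

\emph{Step 2: a monotonicity formula.} For $t\geq1$ consider the rescaled energy
$$\mathcal G(t)=t^{1-2/d}F+\frac1{2d}t^{-2/d}M_2\geq0.$$
By \eqref{diss},
$$t^{2/d}\mathcal G'=\frac{d-2}dF-tD+\frac1d\int u\,x\cdot b-\frac{M_2}{d^2t}.$$
Let $\langle\Theta\rangle=\frac d{\sigma_d}\int_{\mathbb S^{d-1}}[\Theta]_e\,de$, and write $X_e=X\cdot e$, so that $\langle X_eY_e\rangle=\int u\,X\cdot Y$. By \eqref{virial} and \eqref{steiner},
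$$(d-2)\F(u)=\langle x_e\beta_e\rangle\leq\langle(x_e-z)\beta_e\rangle=\langle(x_e-z)b_e\rangle-\langle(x_e-z)\partial_ew\rangle.$$
Put $\hat b=b-x/(dt)$. Using $\langle zx_e\rangle=\langle z^2\rangle$ and \eqref{chord}, we obtain
$$t^{2/d}\mathcal G'\leq-\Big\langle t\hat b_e^2+\frac{z\hat b_e}d+\frac{z^2}{d^2t}\Big\rangle-t\|\Delta w\|_2^2+\mathcal R,\qquad\mathcal R=C\|\nabla w\|_2^2+C\int u^{1-1/d}|\nabla w|.$$
The expression in brackets is at least $\frac34t\hat b_e^2$.

To estimate $\mathcal R$, note that Duhamel's formula gives $|\widehat w(k)|\leq|\widehat v_0(k)|+2M|k|^{-2}$. Splitting frequencies at $|k|=(\eps t)^{-1/2}$, we get for any $\eps>0$
$$\|\nabla w\|_2^2\leq\eps t\|\Delta w\|_2^2+C_\eps t^{-\omega},\qquad\omega=\min\{1,(d-2)/2\}.$$
If $d\geq4$, then $u^{1-1/d}$ is bounded in $L^{2d/(d+2)}$, so $\int u^{1-1/d}|\nabla w|\leq C\|\Delta w\|_2$. If $d=3$, then
$$\int u^{2/3}|\nabla w|\leq C\|\nabla w\|_3\leq C\big(\|\nabla w\|_2\|\Delta w\|_2\big)^{1/2}\leq t^{-1/2}+Ct^{1/2}\|\nabla w\|_2\|\Delta w\|_2.$$
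In both cases Young's inequality gives $\mathcal R\leq\frac t2\|\Delta w\|_2^2+Ct^{-\omega}$. Hence
\begin{equation}
\mathcal G'\leq-\frac12t^{1-2/d}\Big(\int u\Big|b-\frac x{dt}\Big|^2+\|\Delta w\|_2^2\Big)+Ct^{-\omega-2/d},\label{mono}
\end{equation}
and $\omega+2/d>1$.

It follows that $\mathcal G$ is bounded, and that the first term on the right of \eqref{mono} is integrable. By \eqref{compare} we can choose $t_n\to\infty$ such that $u_n(x)=t_nu(t_n^{1/d}x,t_n)$ satisfies
$$M_2(u_n)\leq C,\qquad\int u_n|\beta_n-x/d|^2\to0.$$
In particular $\D(u_n)\leq C$.

\emph{Step 3: the limit.} Suppose $M>M_c$. A subsequence of $u_n$ converges to a measure of mass $M$, which is a Dirac mass by Proposition \ref{prop:rigid}. Choose $r_n\to0$ and $x_n$ such that
$$u_n(B(x_n,2r_n))=\sup_xu_n(B(x,2r_n))=\min\{\eps_0,M/2\}.$$
The functions $\hat u_n=r_n^du_n(x_n+r_n\,\cdot)$ satisfy $\D(\hat u_n)\leq Cr_n^{2d-2}$. By Lemma \ref{lem:reg} they are bounded in $L^2_{loc}$. By Proposition \ref{prop:rigid} a subsequence converges to some $U_{\lambda,a}$. After adjusting $x_n$ and $r_n$, the limit is $U$.

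Fix a small $\rho>0$, and let $R_n$ be the largest power of $2$ below $\rho/r_n$. For large $n$, Lemma \ref{lem:annuli} with $\vartheta=1/14$ applies to $\hat u_n$ for $r=16,32,\dots,R_n$. Summing,
$$\hat u_n(B_{2R_n}\setminus B_{16})\leq\tfrac12\hat u_n(B_{16R_n}\setminus B_2)+C\rho^{d-1}.$$
Both masses in this inequality tend to $M-M_c$. Thus $M-M_c\leq C\rho^{d-1}$ for all small $\rho$, which is a contradiction.
\end{proof}

\subsection{Unbounded solutions blow up in finite time}
In this subsection $N$ is unbounded on $[0,T)$, where $T\leq\infty$, and the mass is arbitrary. By (S1), $\|\nabla v\|_\infty$ is unbounded too. Let $L_*=\|\nabla V\|_\infty$. For large $k$, let $t_k$ be the first time at which $\|\nabla v\|_\infty=2^{k(d-1)}L_*$. Then $t_k\uparrow T$.

Fix $k$ and apply \eqref{scaling} with $\ell=2^{-k}$, so that $\kappa=2^{-k(d-2)}$. Denote the new time by $s$, with $s=0$ at $t_k$, and keep the names $u,v,F,D$. The times $t_{k\pm1}$ become $s_\pm=4^k(t_{k\pm1}-t_k)$, and
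\begin{equation}
\|\nabla v(s_-)\|_\infty=2^{1-d}L_*,\qquad\|\nabla v(0)\|_\infty=L_*,\qquad\|\nabla v(s)\|_\infty\leq2^{d-1}L_*\ \text{ for }s\leq s_+.\label{record}
\end{equation}
There are $K$ and $\alpha$, independent of large $k$, such that on $[s_-,s_+]$
\begin{equation}
\|u\|_{C^\alpha}+\|D^2v\|_\infty+\|v_s\|_\infty\leq K,\qquad\|u(s)-u(s')\|_\infty\leq K|(s-s')/\kappa|^{\alpha/2}.\label{bounds}
\end{equation}
The bounds on $u$ are (S1) and (S2). Those on $v$ follow from Duhamel's formula and
$$\|D^2e^{\sigma\Delta}u\|_\infty\leq C\min\{\sigma^{\alpha/2-1}\|u\|_{C^\alpha},\,\sigma^{-1-d/2}M\}.$$
By interpolation,
\begin{equation}
\|v(s)-v(s')\|_{C^1}\leq C|s-s'|^{1/2}\qquad\text{for }|s-s'|\leq1.\label{slowv}
\end{equation}
In particular $|s_\pm|\geq1/C$.

The next proposition treats the case where the scale decreases with little loss of energy.

\begin{proposition}\label{prop:slow}
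For every $\theta>1/4$ there is $\delta>0$ with the following property. If $\kappa\leq\delta$, $0<s_1\leq s_+$, and $|F|\leq\delta$ on $J=[s_-,s_1]$, then $s_1\leq\theta|s_-|$.
\end{proposition}

\begin{proof}
We have $\int_JD\leq2\delta$. Below, $o(1)$ tends to zero with $\delta$, uniformly in $k$ and $s$. Fix $\lambda_0\in(1,2)$ with $\frac34<\theta(\lambda_0^2-1)$.

\emph{Step 1: tracking an aggregate.} Each $s\in J$ is within $\sqrt\delta$ of a time in $J$ at which $D\leq2\sqrt\delta$. At that time Corollary \ref{cor:dec} applies, by \eqref{compare}. It gives $\|\nabla w\|_2^2=2(F-\F)=o(1)$. By the Sobolev inequality and \eqref{bounds}, $w=o(1)$ in $C^1(\R^d)$ at that time. Using \eqref{slowv}, we conclude:
\begin{itemize}
\item[$(*)$] For each fixed $R$, each $s\in J$ and each ball of radius $R$, the function $v(s)$ is within $o(1)$ of $0$ or of some $V_{\lambda,a}$, in the $C^1$ norm on that ball.
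\end{itemize}
Apply this at $s=0$, near a point where $|\nabla v|$ is almost maximal. By \eqref{record}, $v(0)$ is close there to some $V_{\lambda,a}$ with $\lambda=1+o(1)$.

Given $(\lambda,a)$, let $y=(x-a)/\lambda$ and
$$\tilde u(y)=\lambda^du(x),\quad\tilde v(y)=\lambda^{d-2}v(x),\quad\tilde w(y)=\lambda^{d-2}w(x),\quad\tilde b(y)=\lambda^{d-1}b(x).$$
We fix the parameters by the condition
\begin{equation}
\Omega(\tilde v-V)=0.\label{orth}
\end{equation}
By \eqref{basis}, the Jacobian of this condition in $(\lambda,a)$ is invertible when $\tilde v$ is close to $V$ in $C^1(B_2)$. The implicit function theorem gives Lipschitz functions $\lambda(s),a(s)$ near $s=0$. Differentiating \eqref{orth}, we get
\begin{equation}
|\dot\lambda|+|\dot a|\leq C\|v_s\|_{L^2(B(a,\lambda))}\leq C\min\{1,\sqrt D\}.\label{param}
\end{equation}
As long as $\tilde v$ stays in a fixed small neighborhood of $V$, $(*)$ and \eqref{orth} improve this closeness to
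\begin{equation}
\|\tilde v-V\|_{C^1(B_R)}=o(1)\qquad\text{for each fixed }R.\label{close}
\end{equation}
By \eqref{record} we then have $\lambda\geq\frac12-o(1)$. So the parameters can be continued, with \eqref{close}, to the maximal interval $J'\subset J$ containing $0$ on which $\lambda\leq\lambda_0$. By the first equality in \eqref{record}, $s_-\notin J'$. Hence the left endpoint $s_0$ of $J'$ satisfies
$$s_-<s_0<0,\qquad\lambda(s_0)=\lambda_0.$$

\emph{Step 2: the trapped mass cannot decrease.} Let $\Sigma$ be the moving shell $\{2\leq|y|\leq3\}$, and let $\Phi=\vartheta(3-|y|)$. By \eqref{close} we can fix $\vartheta>0$ so small that $\nabla\Phi\cdot\nabla(v-\Phi)\geq c_1>0$ on $\Sigma$. Take a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[\vartheta/2,\infty)$. Define the \emph{trapped mass}
$$M_*(s)=\int_{|y|<2}u\,dx+\int_\Sigma\int_0^p\chi(\Phi-\sigma)f'(\sigma)\,d\sigma\,dx.$$
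It is continuous on $J'$, and $\tilde u(B_2)\leq M_*\leq\tilde u(B_3)$.

Consider times at which $p<\vartheta'$ on $\Sigma$, where $\vartheta'\leq\vartheta/4$ will be fixed below. Then the weight $\chi(\Phi-\sigma)$ equals $1$ for $|y|$ near $2$, so (S3) applies to $M_*$. On $\Sigma$ put
$$g_0=\int_0^pf(\sigma)\chi'(\Phi-\sigma)\,d\sigma,\qquad g_1=\int_0^pf'(\sigma)\chi'(\Phi-\sigma)\,d\sigma.$$
Both vanish on $\partial\Sigma$, and $0\leq g_0\leq pg_1$. An integration by parts in $\sigma$ shows that
$$u\,\chi'(\Phi-p)\nabla(\Phi-p)=g_1\nabla\Phi-\nabla g_0.$$
Writing $b=\nabla(\Phi-p)+\nabla(v-\Phi)$, we obtain
\begin{align*}
\kappa\dot M_*&=\int_\Sigma u\,\chi'(\Phi-p)\nabla(\Phi-p)\cdot b+\kappa\int_\Sigma g_1\Phi_s\\
&\geq\int_\Sigma g_1\Big(\nabla\Phi\cdot\nabla(v-\Phi)-p\,|\Delta(v-\Phi)|-\kappa|\Phi_s|\Big).
\end{align*}
By \eqref{bounds} and \eqref{param}, the bracket is at least $c_1-C\vartheta'-C\kappa$. So for small $\vartheta'$ and $\delta$ we have $\dot M_*\geq0$ at all such times.

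Let $\mu_2$ be the value of $V$ on $\partial B_2$, and define $\eps_1>0$ by $\int f(V-\mu_2)=M_c+2\eps_1$. We claim that for small $\delta$,
\begin{equation}
M_*(s)\leq M_c+\eps_1\quad\Longrightarrow\quad p(s)<\vartheta'\text{ on }\Sigma.\label{claim}
\end{equation}
Otherwise take counterexamples with $\delta\to0$. By \eqref{diss}, within $\kappa\sqrt\delta$ of $s$ there is a time at which $\int u|b|^2\leq2\sqrt\delta$. By \eqref{bounds} and \eqref{close}, a subsequence of $\tilde u(s)$ converges locally uniformly to a function $u_\infty$ with $\nabla u_\infty^m=u_\infty\nabla V$. On each component of $\{u_\infty>0\}$ the pressure is $V$ minus a constant. The superlevel sets of $V$ are connected and nested, so $u_\infty=f(V-\mu')$ for a single constant $\mu'$. As $u_\infty$ does not vanish identically outside $B_2$, we have $\mu'<\mu_2$. Hence $u_\infty(B_2)\geq M_c+2\eps_1$, which is a contradiction.

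It follows that the \emph{mass excess}
$$\eps(s):=\min\{M_*(s)-M_c,\ \eps_1\}$$
is nondecreasing on $J'$.

\emph{Step 3: the equation for the scale.} Let $\psi_{\lambda,a}=\lambda^{-d}\psi(y)$ and $\phi_{\lambda,a}=\phi(y)$. Define
$$\mathcal V=\frac{\|\psi\|_2^2}{d-2}\lambda^{2-d}+\int\psi_{\lambda,a}(v-V_{\lambda,a})-\kappa\Big(\int\phi_{\lambda,a}u+M_2(U)\log\lambda\Big).$$
We claim that, almost everywhere in $J'$,
\begin{equation}
\dot{\mathcal V}=\gamma\lambda^{-d}\eps+O(D).\label{scale}
\end{equation}
We have $\partial_\lambda V_{\lambda,a}=-\lambda^{1-d}\psi(y)$ and $\partial_s\psi_{\lambda,a}=-\nabla\cdot(\psi_{\lambda,a}(\dot a+\dot\lambda y))$. Also $\int\psi\nabla V=0$ and $\int U\nabla\phi=0$ by parity, and $\int Uy\cdot\nabla\phi=M_2(U)$. Therefore
\begin{align}
\dot{\mathcal V}={}&\lambda^{-d}\Big(\int\psi\,\Delta\tilde w-\int\tilde u\,\tilde b\cdot\nabla\phi\Big)\notag\\
&+\lambda^{1-d}\int\psi\,(\dot a+\dot\lambda y)\cdot\nabla(\tilde v-V)+\frac\kappa\lambda\int(\tilde u-U)(\dot a+\dot\lambda y)\cdot\nabla\phi.\label{dV}
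\end{align}
Fix a small $\eta_1>0$, independent of $\delta$. If $D\geq\eta_1$, then $\dot{\mathcal V}$ and $\eps$ are both $O(1+\sqrt D)=O(D)$, and \eqref{scale} holds.

If $D\leq\eta_1$, then $\nabla\tilde w$ is $O(\sqrt D)$ in $L^{2d/(d-2)}$, and hence uniformly small by \eqref{bounds}. So Proposition \ref{prop:error} applies to $\tilde u$, and $E\leq CD$ by \eqref{compare} and \eqref{orth}. By \eqref{dist} and \eqref{param}, the second line of \eqref{dV} is $O(D)$. Also by \eqref{dist}, $M_*-M_c=O(\sqrt D)$, and so $\eps=\tilde u(B_2)-M_c+O(D)$. Finally $\tilde b=\tilde\beta+\nabla\tilde w$, so \eqref{excess}, \eqref{dist} and \eqref{psi} give
$$\int\tilde u\,\tilde b\cdot\nabla\phi=-\gamma\eps+\int U\,y\cdot\nabla\tilde w+O(D)=-\gamma\eps+\int\psi\,\Delta\tilde w+O(D).$$
This proves \eqref{scale}.

\emph{Step 4: conclusion.} Let $\mathcal W=\big((d-2)\mathcal V/\|\psi\|_2^2\big)^{-2/(d-2)}$ and $\gamma'=2\gamma/\|\psi\|_2^2$. By \eqref{close} and \eqref{scale},
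$$\mathcal W=\lambda^2+o(1),\qquad\dot{\mathcal W}=-(1+o(1))\gamma'\eps+O(D).$$
On $[s_0,0]$ we have $\eps\leq\eps(0)$. Integrating,
$$\lambda_0^2-1-o(1)\leq(1+o(1))\,\gamma'\,\eps(0)_+\,|s_-|.$$
In particular $\eps(0)>0$. For $s\geq0$ in $J'$ we have $\eps\geq\eps(0)$, and so
$$\tfrac14-o(1)\leq\mathcal W(s)\leq1+o(1)-(1-o(1))\,\gamma'\,\eps(0)\,s.$$
Thus $\lambda\leq1+o(1)<\lambda_0$ for these times, and $J'$ reaches $s_1$. The last two inequalities give
$$s_1\leq\frac{3/4+o(1)}{\lambda_0^2-1}\,|s_-|\leq\theta|s_-|$$
when $\delta$ is small.
\end{proof}

\begin{theorem}\label{thm:unbounded}
If $N$ is unbounded, then $T<\infty$. For every $\eta>0$ there is $C$ such that $C^{-1}(T-t)^{-d/2}\leq N(t)\leq C(T-t)^{-d/2-\eta}$ for $t$ near $T$.
\end{theorem}

\begin{proof}
Fix $\theta\in(\frac14,1)$, and take $\delta$ from Proposition \ref{prop:slow}. The rescaled energy is at most $\kappa$ times the energy of the initial data. So for large $k$ we have $\kappa\leq\delta$ and $F\leq\delta$.

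Let $s_1$ be the first time in $[0,s_+]$ at which $F\leq-\delta$, or $s_1=s_+$ if there is none. By Proposition \ref{prop:slow}, $s_1\leq\theta|s_-|$. On $(s_1,s_+)$ we have $\F(u)\leq F\leq-\delta$. So $D\geq1/C_\delta$ there, by Corollary \ref{cor:dec} and \eqref{compare}. On the other hand $F\geq\F(u)\geq-C$, by \eqref{bounds}. Hence $s_+-s_1\leq C_\delta$. In the original variables this reads
$$t_{k+1}-t_k\leq\theta(t_k-t_{k-1})+C_\delta4^{-k}\qquad\text{for all large }k.$$
Therefore $T<\infty$ and $T-t_k\leq C\theta^k$. Since $s_+\geq1/C$, we also have $T-t_k\geq4^{-k}/C$. By (S1) and \eqref{gradv}, $N(t)$ is comparable to $2^{kd}$ on $[t_k,t_{k+1}]$. Taking $\theta$ close to $\frac14$ gives the stated rates.
\end{proof}

Theorems \ref{thm:bounded} and \ref{thm:unbounded} prove Theorem \ref{thm:alt}, and with it Theorem \ref{thm:main}.

\begin{remark}
\textup{Since the proof uses compactness, it gives no explicit bound for $T$. We have not shown that the loss $\eta$ in the rate can be removed. We also do not treat degradation of the chemical. This would screen the attraction at large distances, on which the proof of Theorem \ref{thm:bounded} relies.}
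\end{remark}

\end{document}
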